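\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,fullpage}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newenvironment{proof}{\par\noindent{\bf Proof:}}{\hfill$\Box$\par\medskip}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\title{Dynamic DFS in Directed Graphs:\\ no harder than online matrix-vector multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In an undirected graph, a depth first search (DFS) tree can be repaired after an update much faster than it can be rebuilt. We study two settings where this has remained unknown: directed graphs, and the \emph{ordered} DFS tree, which must follow the adjacency lists. Rebuilding takes $\Theta(n^2)$ time in a dense graph on $n$ vertices. We prove the following.

\begin{enumerate}
\item {\em Equivalence with OMv}: The ordered DFS forest of a directed graph can be maintained under vertex updates in truly subquadratic time if and only if online Boolean matrix-vector multiplication (OMv) has a truly subcubic algorithm.
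\item {\em Fully dynamic ordered DFS}: Unconditionally, this forest can be maintained in $n^2/2^{\Omega(\sqrt{\log n})}$ amortized time per vertex or edge update.
\item {\em Ordered DFS with lookahead}: If the next $n^{\eta}$ updates are known, where $0<\eta\le 0.32$, the amortized time is $n^{2-\eta/4+o(1)}$.
\item {\em Fully dynamic DFS in acyclic graphs}: A DFS tree of a directed acyclic graph can be maintained in $O(n^{1.529})$ worst case time per edge update against an oblivious adversary.
\end{enumerate}

To our knowledge, these are the first fully dynamic DFS algorithms for directed graphs that beat recomputation by more than polylogarithmic factors. The first three results extend to strongly connected components, BFS trees, and the evaluation of Boolean circuits.

\section{Introduction}

Many classical uses of depth first search concern directed graphs, among them strongly connected components and topological sorting \cite{Tarjan72}. A graph usually has many DFS trees. Once we fix the order in which roots and outgoing edges are tried, the outcome is unique, and we call it the \emph{ordered DFS forest}. This is what the textbook procedure returns, in $O(m+n)$ time on a graph with $n$ vertices and $m$ edges.

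A \emph{fully dynamic} algorithm has to report the solution after each of an online sequence of insertions and deletions. An \emph{edge update} inserts or deletes one edge. A \emph{vertex update} may change all the edges incident on one vertex. We ask how much of the cost of the textbook procedure can be avoided after such an update.

\subsection{Existing results on dynamic DFS}

Baswana, Chaudhury, Choudhary and Khan \cite{BCCK} showed that a DFS tree of an undirected graph can be maintained in $\Ot(\sqrt{mn})$ worst case time per vertex or edge update.\footnote{$\Ot(\cdot)$ suppresses factors polylogarithmic in $n$.} The logarithmic factors were later reduced \cite{BGT}, and edge insertions alone can be handled in $O(n)$ time \cite{CDWZZ}. These algorithms walk along old tree paths in whichever direction is convenient, and they choose which DFS tree to output. The first freedom is absent in a directed graph, and the second is absent in ordered DFS.

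For directed acyclic graphs (DAGs), Franciosa et al.\ \cite{FGN} process any sequence of insertions in $O(mn)$ total time. Baswana and Choudhary \cite{BC} process any sequence of deletions in $O(mn\log n)$ expected total time. Yang et al.\ \cite{Yang} gave a practical fully dynamic algorithm for general directed graphs, which does not improve on recomputation in the worst case. The closest subquadratic result is by Karczmarz et al.\ \cite{KMS}. They report a reachability tree of a fully dynamic DAG in $O(n^{1.765})$ time against an adaptive adversary, but this tree need not be a DFS tree.

Ordered DFS has appeared harder still. It is $P$-complete \cite{Reif}, and polylogarithmic update time for it would give the same for all of $P$ \cite{MSVT}. For this reason \cite{BCCK} sets it apart from the problem of maintaining an arbitrary DFS tree. Two questions thus remain:
\begin{itemize}
\item Can a fully dynamic algorithm beat recomputation of a DFS tree in directed graphs?
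\item How much harder is it to maintain the ordered DFS forest than an arbitrary DFS tree?
\end{itemize}

\subsection{Our results}

In the OMv problem \cite{HKNS}, an $N\times N$ Boolean matrix $M$ is preprocessed in polynomial time. Then $N$ vectors $x$ arrive, and each Boolean product $Mx$ is due before the next vector is seen. For every fixed input, all answers must be correct with probability at least $2/3$. The problem is mostly used to prove lower bounds. Our main theorem uses it as an algorithm.

\begin{theorem}\label{thm:main}
Suppose OMv can be solved in $O(N^{3-\eps})$ time after $O(N^a)$ preprocessing, where $0<\eps\le1$ and $a\ge3$. Let $c=\lceil (a-2)/\eps\rceil$. Then the ordered DFS forest of a directed graph can be maintained under $t$ vertex updates in total time
\[ O(n^{2.3})+t\cdot\Ot\big(n^{2-1/(80c^2)}\big). \]
If the OMv algorithm takes $O(N^{2-\eps})$ worst case time per vector, the update bound is worst case as well.
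\end{theorem}

Conversely, truly subquadratic update time for \emph{any} DFS tree from a fixed source, even in a DAG, gives a truly subcubic OMv algorithm (Theorem~\ref{thm:lower}). So, under vertex updates, the $P$-complete ordered problem admits a polynomial speedup exactly when the unordered problem does. We also obtain three unconditional algorithms.

\begin{enumerate}
\item {\em Fully dynamic ordered DFS} (Theorem~\ref{thm:uncond}): We process $t$ vertex updates in $n^{2+o(1)}+t\cdot n^2/2^{\Omega(\sqrt{\log n})}$ time. The saving has the same form as in the OMv algorithm of Larsen and Williams \cite{LW}.
\item {\em Ordered DFS with lookahead} (Theorem~\ref{thm:look}): Knowing the next $n^\eta$ vertex updates gives a deterministic algorithm with $n^{2-\eta/4+o(1)}$ amortized update time.
\item {\em Fully dynamic DFS in a DAG} (Theorem~\ref{thm:dag}): Under edge updates, DFS reduces to dynamic reachability. This gives $O(n^{1.529})$ worst case update time.
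\end{enumerate}

The algorithms without lookahead are Monte Carlo. Those for ordered DFS work against an adaptive adversary, since their output is unique. They also cover ordered DFS in undirected graphs. The DAG algorithm needs an oblivious adversary. All our gains are for dense graphs. We do \emph{not} obtain an unconditional polynomial saving for online updates to general directed graphs.

Other problems known to be equivalent to OMv include several non-Boolean matrix-vector products \cite{HP} and approximate vertex cover in dynamic bipartite graphs \cite{Liu}. Alman and Vassilevska Williams \cite{AV} recently refuted hinted variants of the OMv conjecture for thin hints. By Theorem~\ref{thm:main}, a polynomial improvement for OMv itself would carry over to DFS.

\subsection{Applications of fully dynamic ordered DFS}

Our algorithms simulate any procedure that asks $O(n)$ times for the first neighbor of a vertex in a shrinking set. Hence the same bounds hold for strongly connected components, BFS trees, the lexicographically first maximal independent set, and circuits of $n$ NOR gates with unbounded fan-in. Under vertex updates, each of these problems is equivalent to OMv.

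\subsection{Main Idea}

The costly step of a search is to certify that a vertex has no unvisited neighbor left. A matrix-vector product does this for all vertices at once, but only for one set of unvisited vertices. That set changes $n$ times during a search, and we can afford few products. Integer products could be corrected by subtracting the recently visited vertices. Boolean products cannot.

We therefore identify, by sampling, the vertices that may soon run out of unvisited neighbors. If there are many of them, we list their remaining neighbors once and for all. This can happen only a few times. If there are few, we try to give each of them some \emph{private} unvisited neighbors. A vertex that gets them is rarely found empty, because that would use up many vertices of its own. A vertex that does not get them has almost all of its unvisited neighbors in the small set already handed out. Its other neighbors are so few that they can be listed very cheaply, and hence often.

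Section~\ref{sec:prelim} reduces a search to simple tests on fixed matrices. Section~\ref{sec:look} performs these tests with lookahead. Section~\ref{sec:ds} builds the data structure for listing, and Section~\ref{sec:full} gives the main algorithm. Section~\ref{sec:dag} treats DAGs. Applications and lower bounds follow in Sections~\ref{sec:app} and \ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

We work on a word RAM, with vertex set $V=\{1,\dots,n\}$. An absent vertex is represented by an isolated one. Every edge has a key, and the keys are stored in an $n\times n$ array. A vertex update replaces the edges incident on one vertex, together with their keys. It may also specify a new order for the roots. We use the following notation.
\begin{itemize}
\itemsep0em
\item $N(v)$: the out-neighbors of $v$, sorted by key, with ties broken by name.
\item $x\leadsto y$: there is a directed path, possibly empty, from $x$ to $y$.
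\item w.h.p.: with probability at least $1-n^{-C}$, for any desired constant $C$. Update sequences have polynomial length.
\end{itemize}

We use two results on matrix multiplication. Over $\mathbb F_2$, an $N\times N^{0.1}$ matrix and an $N^{0.1}\times N$ matrix can be multiplied in $\Ot(N^2)$ time \cite{Cop,Wil}. For $\eta\le0.32$, the integer product of an $N\times N$ and an $N\times N^\eta$ zero-one matrix takes $N^{2+o(1)}$ time \cite{VXXZ}.

\subsection{Properties of a DFS tree}

Let $T$ be a tree in $G$, directed away from its root $r$, that spans the vertices reachable from $r$. Fix an order on the children of each vertex. An edge $(x,y)$ between vertices of $T$ is an \emph{anti-cross edge} if $x$ precedes $y$ in preorder and $y$ is not a descendant of $x$. It is standard that $T$ is a DFS tree if and only if there is no anti-cross edge \cite{Tarjan72,FGN}.

The ordered DFS forest is better described by the questions asked while computing it.

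\begin{definition}
A \emph{run} on $G$ starts with a set $U\subseteq V$. It is an online sequence of removals of vertices from $U$, mixed with at most $2n$ queries $\mathit{First}(v)$. Such a query returns the first vertex of $N(v)$ that lies in $U$, or reports that there is none.
\end{definition}

Ordered DFS is a run in which $U$ is the set of unvisited vertices. Indeed, each query either discovers a vertex or finishes one.

\subsection{Reducing a run to tests}\label{sec:tests}

Let $G_0$ be an earlier snapshot of $G$. Let $Z$ be the set of vertices updated since then; we shall always have $|Z|=O(\sqrt n)$. At the start of a run we collect and sort the $O(n|Z|)$ current edges with an endpoint in $Z$. One advancing pointer per vertex answers all queries restricted to these edges. This takes $\Ot(n^{3/2})$ time in total. Every other edge is an edge of $G_0$ with an unchanged key. For $v\notin Z$, we get $\mathit{First}(v)$ by comparing the restricted answer with the answer in $G_0$ for the set $U\setminus Z$. It therefore suffices to carry out runs on the fixed graph $G_0$.

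Let $g\le n$ be a parameter. Cut each list $N(v)$ of $G_0$ into $g$ consecutive \emph{chunks} of at most $\lceil n/g\rceil$ vertices. Such bucketing is familiar from min-max products; see \cite{HP}. Define $n\times n$ Boolean matrices $B_1,\dots,B_g$ by setting $B_l[v,y]=1$ if $y$ is in the $l$-th chunk of $v$. A row is \emph{exhausted} if none of its ones lies in a column of $U$. A \emph{test} decides whether a given row of a given matrix is exhausted.

Each vertex keeps a pointer to a chunk, initially its first. To answer $\mathit{First}(v)$, we test the row of that chunk, and advance the pointer as long as the row is exhausted. At the first row that is not exhausted, we scan its chunk for the answer. This is correct because $U$ only shrinks. There are at most $2n$ scans, which proves the following lemma.

\begin{lemma}\label{lem:tests}
Given the chunks of $G_0$, a run on $G$ takes $\Ot(n^2/g+n^{3/2})$ time plus the time for its tests. Each of the $ng$ rows is found exhausted at most once, and at most $2n$ tests have the other outcome.
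\end{lemma}

\section{Handling updates known in advance}\label{sec:look}

We begin with an easy case, in which counting is available. Suppose the next $L=\lceil n^\eta\rceil$ updates are known. As in algorithms for transitive closure with lookahead \cite{SM}, we treat them as a batch. We take a snapshot, build $B_1,\dots,B_g$ in $\Ot(gn^2)$ time, and execute the $L$ searches side by side.

Divide each search into epochs of $\Delta=\lceil n/g^2\rceil$ removals. A search that completes an epoch waits for the others. At the start of each epoch, we multiply every $B_l$ by the $n\times L$ matrix whose columns are the indicator vectors of the current sets $U$. This gives, for each search and each row, the number of ones of the row in $U$. A test subtracts the ones in the at most $\Delta$ columns removed since then, and compares the result with zero.

There are $O(g^2)$ epochs and $O(ng)$ tests per search. By Lemma~\ref{lem:tests}, the time per search is
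\[ g^3n^{2+o(1)}/L+O(ng\Delta)+\Ot(n^2/g+n^{3/2}). \]
Choosing $g=\lceil L^{1/4}\rceil$ gives the following theorem.

\begin{theorem}\label{thm:look}
Let $0<\eta\le0.32$. If the next $\lceil n^\eta\rceil$ vertex updates are always known, the ordered DFS forest of a directed graph can be maintained deterministically in $n^{2-\eta/4+o(1)}$ amortized time per update.
\end{theorem}

\section{Data Structure}\label{sec:ds}

Without lookahead, we replace counting by listing the ones of sparse submatrices.

\begin{definition}
An \emph{$(s,c)$-lister} for an $n\times n$ Boolean matrix answers online queries of the following kind. Given a set $R$ of rows and a set $C$ of columns, it reports w.h.p.\ all the ones in $R\times C$. If there are $k$ of them, the query is charged
\[ \Ot(n^2/s+k\,s^c) \]
time. In addition, the lister may use $\Ot(n^2s^c)$ \emph{setup time} in total, at any moments of its life.
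\end{definition}

A large $s$ makes each query cheap but each reported entry expensive. Our algorithm will need two listers with very different values of $s$.

\subsection{A lister from an OMv algorithm}

Take the OMv algorithm and the constant $c$ of Theorem~\ref{thm:main}. Suppose $s^c\le n$, and let $b=\lceil s^{1/\eps}\rceil$. Pad the matrix, cut it into $b\times b$ blocks, and preprocess each block for OMv.

For a query $(R,C)$, multiply each block by the matching part of the indicator vector of $C$. Whenever the result is $1$ for a row of $R$, scan the $b$ entries of that row in the block. Every scan finds a one of $R\times C$, so the scans take $O(kb)=O(ks^c)$ time.

After every $b$ queries we undo the changes to memory, which returns the blocks to their preprocessed states. A complete batch of $b$ queries costs $O(b^{3-\eps})$ per block. This is $O(n^2/b^\eps)=O(n^2/s)$ per query over all blocks. The preprocessing and the last incomplete batch cost $O((n/b)^2b^a)=O(n^2s^c)$, and we count them as setup time. If the OMv algorithm has a worst case bound per vector, we undo after every query, and all the setup time is spent in advance.

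We run $O(\log n)$ independent copies and take majorities. As long as the majorities are correct, they reveal nothing about the coins of the copies. Hence queries may depend on earlier answers. We have shown the following.

\begin{lemma}\label{lem:omv}
Under the hypothesis of Theorem~\ref{thm:main}, an $(s,c)$-lister exists whenever $s^c\le n$.
\end{lemma}

\subsection{An unconditional lister}

The next construction is a listing version of the algorithm of Larsen and Williams \cite{LW}. Its subroutine is the polynomial method of Abboud, Williams and Yu \cite{AWY}. We include the proofs because we need output sensitivity and a range of parameters.

\begin{lemma}\label{lem:ov}
There is a constant $c_0>0$ such that the following holds for $2\le s\le2^{c_0\sqrt{\log n}}$. Suppose we have two lists of at most $n$ vectors in $\{0,1\}^z$, where $z\le s^3$, each cut into at most $\lceil n/s\rceil$ groups of size at most $s$. Then in $\Ot(n^2/s^2)$ time we can find w.h.p.\ all pairs of groups, one from each list, that contain two vectors with disjoint supports.
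\end{lemma}
\begin{proof}
Let $d=\lceil2\log_2s\rceil+4$, and pick $w_1,\dots,w_d\in\{0,1\}^z$ at random. Over $\mathbb F_2$, define
\[ P(x,y)=\prod_{h=1}^d\Big(1+\sum_{t=1}^z w_{h,t}\,x_ty_t\Big). \]
This is $1$ if the supports of $x$ and $y$ are disjoint. Otherwise it is $1$ with probability $2^{-d}$. Give each vector $x$ of the first list a random bit $\alpha_x$, and each $y$ of the second a random bit $\beta_y$. For groups $I$ and $J$, consider $\sum_{x\in I,y\in J}\alpha_x\beta_yP(x,y)$.

With probability at least $15/16$, $P$ is the indicator of disjointness on all of $I\times J$. A nonzero bilinear form over $\mathbb F_2$ equals $1$ with probability at least $1/4$. So the sum is $1$ with probability at most $1/16$ if there is no disjoint pair, and at least $15/64$ if there is one. The two cases are distinguished by $O(\log n)$ repetitions.

Expanding $P$ gives at most $(z+1)^d$ terms, each a function of $x$ times a function of $y$. For small $c_0$, we have $(z+1)^d\le(n/s)^{0.1}$. Thus all the sums are the entries of one rectangular matrix product, which takes $\Ot(n^2/s^2)$ time.
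\end{proof}

The lister stores some past queries $R_t\times C_t$. A position is \emph{seen} if it lies in a stored rectangle. We keep a table of the seen positions and a list of the seen ones. Give each row the vector recording which sets $R_t$ contain it, and each column the corresponding vector for the sets $C_t$. A position is unseen exactly when these two vectors have disjoint supports. A query $(R,C)$ is handled as follows.
\begin{enumerate}
\item Scan the list of seen ones, and report those in $R\times C$.
\item Cut $R$ and $C$ into groups of size at most $s$. By Lemma~\ref{lem:ov}, find the pairs of groups that contain an unseen position. Scan these pairs and report their unseen ones. Let $u$ be the number of unseen positions in $R\times C$, and let $k$ be the total number of ones reported.
\item If $u>n^2/s^3$ and $k\le n^2/s^4$, store $R\times C$ and update the table, the list and the vectors.
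\end{enumerate}

Each stored rectangle makes more than $n^2/s^3$ new positions seen. So at most $s^3$ rectangles are ever stored, as Lemma~\ref{lem:ov} requires. The list therefore has at most $n^2/s$ entries.

The scans in step 2 take $O(\min(us^2,n^2))$ time. This is $O(n^2/s)$ if $u\le n^2/s^3$, and it is $O(ks^4)$ if $k>n^2/s^4$. In the remaining case the rectangle is stored, and we charge $O(n^2)$ to the setup time. This proves the following lemma.

\begin{lemma}\label{lem:lw}
An $(s,4)$-lister exists for $2\le s\le2^{c_0\sqrt{\log n}}$. Its setup time is $O(n^2s^3)$.
\end{lemma}

\section{Fully dynamic ordered DFS}\label{sec:full}

We now perform the tests of Lemma~\ref{lem:tests} online. Let $c\ge1$ be a constant integer and let $g\ge2$. Set
\[ K=g^2,\qquad s_1=K^3,\qquad E=Ks_1^c,\qquad s_2=KE=g^{6c+4}, \]
\[ \Delta=\lceil n/E\rceil,\qquad \Delta'=\lceil n/s_2^{c+1}\rceil. \]
We assume that
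\begin{equation}\label{eq:range}
s_2^{c+1}\le n^{1/4}.
\end{equation}
Each matrix $B_l$ has an $(s_1,c)$-lister, called \emph{coarse}, and an $(s_2,c)$-lister, called \emph{fine}. The listers are shared by all runs that use the same snapshot. Everything else is reset at the start of a run.

A run is divided into \emph{epochs} of at most $\Delta$ removals, so it has at most $E+1$ of them. A row may receive a \emph{permanent list}, which lasts for the rest of the run, or a \emph{temporary list}, which lasts for the current epoch.

\subsection{Implementation of the algorithm}

At the start of every epoch we apply Procedure Refresh to each matrix $B=B_l$ separately. It uses fresh random bits and a sufficiently large constant $\kappa$.

\medskip\noindent{\bf Procedure Refresh:} Discard the temporary lists, and set $H=\emptyset$.
\begin{enumerate}
\item Draw $\mu=\lceil\kappa(n/\Delta)\log n\rceil$ independent uniform columns. Call a row $v$ without a permanent list \emph{light} if at most $2\mu\Delta/n$ of the draws $y$ satisfy $y\in U$ and $B[v,y]=1$. Let $R$ be the set of light rows.
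\item If $|R|>n/K^2$, query the coarse lister with $(R,U)$. Give each row of $R$ its reported ones as a permanent list, and stop.
\item Otherwise, process the rows $v\in R$ one by one, and make $K$ attempts for each. An attempt draws up to $\lceil\kappa(n/\Delta')\log n\rceil$ uniform columns, looking for some $y\in U\setminus H$ with $B[v,y]=1$. If it finds one, it adds $y$ to $H$ and declares $y$ \emph{private} to $v$. The row is \emph{protected} if all $K$ attempts succeed.
\item Let $R'$ be the set of unprotected rows of $R$. Query the fine lister with $(R',U\setminus H)$. Give each row of $R'$ its reported ones as a temporary list.
\end{enumerate}

\noindent{\bf Procedure Test:} To test row $v$, look for a one in a column of $U$ as follows.
\begin{enumerate}
\item[(i)] If $v$ has a permanent list, scan this list.
\item[(ii)] If $v$ has a temporary list, scan this list and the set $H$.
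\item[(iii)] Otherwise, scan the whole chunk of $v$.
\end{enumerate}

\subsection{Correctness}

A permanent list contains all the ones that its row had in $U$ when the list was made. The same holds for a temporary list together with $H$. Since $U$ only shrinks, every test is correct whenever the listers are. The sampling affects only the running time, through the next lemma.

\begin{lemma}\label{lem:sample}
W.h.p.\ the following hold in every call of Refresh.
\begin{enumerate}
\itemsep0em
\item[(a)] A row that has no permanent list and is not light has more than $\Delta$ ones in $U$.
\item[(b)] A light row has at most $4\Delta$ ones in $U$.
\item[(c)] A row of $R'$ has fewer than $\Delta'$ ones in $U\setminus H$ at the end of step 3.
\end{enumerate}
\end{lemma}
\begin{proof}
For a row with $j$ ones in $U$, the count in step 1 is binomial with mean $\mu j/n$. Since $\mu\Delta/n\ge\kappa\log n$, Chernoff bounds give (a) and (b). If a row has at least $\Delta'$ ones in $U\setminus H$ when an attempt starts, the attempt fails with probability $n^{-\Omega(\kappa)}$. The set $H$ only grows during step 3, which gives (c).
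\end{proof}

\subsection{Time complexity analysis}

Assume the conclusions of Lemma~\ref{lem:sample}. We first bound the work of Refresh on one matrix over a whole run, apart from setup time.

\begin{enumerate}
\item[(i)] {\em Sampling.} Step 1 takes $\Ot(nE)$ time per epoch, and step 3 takes $\Ot(nKs_2^{c+1})$. The total is $\Ot(nE^2+ns_2^{c+2})$. By \eqref{eq:range}, this is $\Ot(n^{11/8})$.
\item[(ii)] {\em Coarse listing.} Each query gives permanent lists to more than $n/K^2$ new rows, so there are at most $K^2$ queries. Each row is listed at most once, so at most $4\Delta n$ ones are reported in total. The cost is
\[ \Ot(K^2\cdot n^2/s_1+\Delta n\,s_1^c)=\Ot(n^2/K). \]
\item[(iii)] {\em Fine listing.} Each query reports at most $n\Delta'$ ones, and so costs $\Ot(n^2/s_2+n\Delta's_2^c)=\Ot(n^2/s_2)$. Over $E+1$ epochs this is $\Ot(n^2/K)$.
\end{enumerate}
Since $K\le n^{1/4}$, Refresh costs $\Ot(n^2/K)$ per matrix. Over all $g$ matrices it costs $\Ot(n^2/g)$.

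We now turn to the tests. Step 3 runs only when $|R|\le n/K^2$, so $|H|\le n/K$. Both kinds of list have length $O(n/K)$ as well. Hence the $O(ng)$ tests of types (i) and (ii) cost $O(n^2/g)$ together. A test of type (iii) costs $O(n/g)$, and we could not afford one for each of the $ng$ rows. The private columns prevent this.

\begin{lemma}\label{lem:private}
In one run, at most $n/K$ rows of each matrix are found exhausted by a test of type (iii).
\end{lemma}
\begin{proof}
Such a row has no list, so in the current epoch it is either not light or protected. If it is not light, it had more than $\Delta$ ones in $U$ when the epoch began, and it cannot be exhausted yet. So it is protected, and all its $K$ private columns have been removed during this epoch. Charge the row to these $K$ removals. Within an epoch, a column is private to at most one row of the matrix. Each column is removed only once in the run. Thus no removal is charged twice.
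\end{proof}

By Lemmas~\ref{lem:tests} and \ref{lem:private}, there are at most $2n+gn/K\le3n$ tests of type (iii). They cost $O(n^2/g)$ in total. So w.h.p.\ a run takes $\Ot(n^2/g)$ time, apart from the setup time of the listers.

\subsection{Periodic rebuilding}\label{sec:rebuild}

We take a new snapshot after every $\lceil\sqrt n\rceil$ updates, and create new chunks, matrices and listers for it. Including all the setup time of the listers, a snapshot costs $\Ot(gn^2s_2^c)$. By \eqref{eq:range}, this is $\Ot(gn^{7/4})=\Ot(n^2/g)$ per update. This establishes the following lemma.

\begin{lemma}\label{lem:general}
Suppose \eqref{eq:range} holds, and $(s_1,c)$-listers and $(s_2,c)$-listers exist. Then $t$ vertex updates, each followed by a run, can be processed w.h.p.\ in $\Ot(gn^2s_2^c+t\,n^2/g)$ time.
\end{lemma}

To prove Theorem~\ref{thm:main}, use Lemma~\ref{lem:omv} and take $g=\lfloor n^{1/(80c^2)}\rfloor$. Condition \eqref{eq:range} holds because $(6c+4)(c+1)\le20c^2$. The first term in Lemma~\ref{lem:general} is then $O(n^{2.3})$.

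For the worst case bound, recall that all the setup time is then spent in advance. So the overlapped periodic rebuilding of \cite{BCCK} applies. We spread the construction for a snapshot over the $\lceil\sqrt n\rceil$ updates that follow it, saving the old value of any key that is overwritten meanwhile. The finished structure serves the next $\lceil\sqrt n\rceil$ updates. We still have $|Z|=O(\sqrt n)$, and each update takes $\Ot(n^2/g)$ time w.h.p. This completes the proof of Theorem~\ref{thm:main}.

Using Lemma~\ref{lem:lw} instead, we take $c=4$ and the largest integer $g$ with $g^{28}\le2^{c_0\sqrt{\log n}}$. This gives the following theorem.

\begin{theorem}\label{thm:uncond}
The ordered DFS forest of a directed graph can be maintained w.h.p.\ under $t$ vertex or edge updates in total time $n^{2+o(1)}+t\cdot n^2/2^{\Omega(\sqrt{\log n})}$.
\end{theorem}

In both theorems, the forest is determined by the updates. Until an error occurs, an adaptive adversary learns nothing about the random bits, so the guarantees hold against such an adversary.

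\section{Fully dynamic DFS in acyclic graphs}\label{sec:dag}

We now allow any DFS tree from a source $r$, and consider edge updates that keep $G$ acyclic. Here an unconditional polynomial saving is possible. We use the following result \cite{DI,San}, in the form stated in \cite{KMS}. There is a Monte Carlo data structure that handles an edge update in $O(n^{1+\rho})$ worst case time, and decides whether $x\leadsto y$ in $O(n^\rho)$ worst case time, where $\rho<0.529$.

We shall build a DFS tree from scratch with $\Ot(n)$ reachability queries. The same approach to bounding the depth of recursion, through a path that separates the search into small parts, underlies parallel DFS \cite{AAK}.

\subsection{Finding the next vertex on a path}

Assume that $n$ is a power of two, by adding isolated vertices. During preprocessing, assign the ranks $1,\dots,n$ to the vertices by a random permutation $\sigma$. For $x\ne y$ with $x\leadsto y$, let
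\[ \Gamma(x,y)=\{w\in N(x): w\leadsto y\}, \]
and let $\mathit{next}(x,y)$ be the element of $\Gamma(x,y)$ of least rank.

For a fixed set $S\subseteq V$, define a DAG $G_S$. It consists of $G$ and, for each vertex $x$, a new vertex $x'$ with edges to $N(x)\cap S$. Then $\Gamma(x,y)$ meets $S$ if and only if $x'\leadsto y$ in $G_S$. An edge update to $G$ changes at most two edges of $G_S$. Similar auxiliary graphs appear in \cite{KMS}. We combine them with the isolation of witnesses by sampling, as in \cite{Seidel}.

\begin{lemma}\label{lem:next}
There is a fixed family of $\Ot(1)$ sets $S$, depending only on $\sigma$, with the following property. For any fixed update sequence, w.h.p.\ every value $\mathit{next}(x,y)$ can be computed from $\Ot(1)$ reachability queries in $G$ and the graphs $G_S$.
\end{lemma}
\begin{proof}
Let $S_t$ be the set of vertices of rank at most $2^t$, and let $d=\lceil\kappa\log n\rceil$. Fix a version of the graph and a pair $x,y$, and write $\Gamma=\Gamma(x,y)$. For $t\ge1$, given that $|\Gamma\cap S_t|=j$, the probability that $\Gamma$ misses $S_{t-1}$ is at most $2^{-j}$. Hence, w.h.p., the first set $S_t$ that meets $\Gamma$ contains at most $d$ elements of $\Gamma$. A union bound makes this true for all pairs and versions. This intersection contains $w^*=\mathit{next}(x,y)$.

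A nonzero difference of two vertex names has fewer than $\log_2n$ prime factors. So one of the first $d\log_2n+1$ primes, say $p$, has the property that $w^*$ is the only element of $\Gamma\cap S_t$ in its residue class modulo $p$.

Our family consists of the sets
\[ \{w\in S_t:\ w\equiv e\!\!\pmod p,\ \text{bit $j$ of $w$ is }1\}, \]
for all $t$, all these primes $p$, all residues $e$, and all bit positions $j$. For each triple $(t,p,e)$, test which of its sets meet $\Gamma$, and read the answers as the bits of a candidate vertex. Keep the candidate if it is in $\Gamma$; this takes one edge lookup and one query. The triple that isolates $w^*$ spells out $w^*$. So $w^*$ is the kept candidate of least rank.
\end{proof}

\subsection{Building the tree}

Call a set $W$ \emph{convex} if every path between two vertices of $W$ stays in $W$. Procedure Build receives a convex set $W$ and a vertex $v\in W$ that reaches all of $W$. It returns a DFS tree of $G[W]$ rooted at $v$. We first call it with $r$ and the set of vertices reachable from $r$.

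\medskip\noindent{\bf Procedure Build$(v,W)$:} If $W=\{v\}$, return this vertex. Otherwise, do the following.
\begin{enumerate}
\item Sample $\lceil\kappa\log n\rceil$ uniform vertices of $W$. Call $x\in W$ \emph{big} if it reaches at least half of the samples. Set $z=v$. Then go once through the big vertices $x$, and set $z=x$ whenever $z\leadsto x$.
\item Form the path $v=v_0,\dots,v_\ell=z$ with $v_{i+1}=\mathit{next}(v_i,z)$. By convexity, it lies in $W$.
\item For each $y\in W$ off this path, find by binary search the largest index $i(y)$ with $v_{i(y)}\leadsto y$. Set $h(y)=\mathit{next}(v_{i(y)},y)$. Let $W_w=\{y:h(y)=w\}$.
\item For each nonempty $W_w$, call Build$(w,W_w)$ and attach the result below $v_{i(w)}$. Among the children of $v_i$, put $v_{i+1}$ first (if $i<\ell$), and then the others by increasing rank.
\end{enumerate}

\begin{lemma}\label{lem:build}
The recursive calls of Build are valid, and the result is a DFS tree of $G[W]$.
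\end{lemma}
\begin{proof}
Let $y$ be off the path, and put $i=i(y)$ and $w=h(y)$. By convexity, $w\in W$. The vertex $w$ is off the path: it is not $v_j$ for $j\le i$ by acyclicity, and no $v_j$ with $j>i$ reaches $y$. Since $w\leadsto y$, the latter fact also gives $i(w)=i$. An out-neighbor of $v_i$ that reaches $w$ also reaches $y$, so $h(w)=w$. Thus $w$ belongs to $W_w$, reaches all of it, and is an out-neighbor of $v_{i(w)}$. Also, all vertices of $W_w$ have the same index $i$.

Give each vertex $y$ off the path the label $\lambda(y)=(-i(y),\sigma(h(y)))$, and compare labels lexicographically. The sets $W_w$ are the classes of equal labels. For vertices $x,y$ off the path,
\begin{equation}\label{eq:mono}
x\leadsto y\quad\Longrightarrow\quad\lambda(y)\le\lambda(x).
\end{equation}
Indeed, $i(y)\ge i(x)$. If these are equal, then $h(x)\in\Gamma(v_{i(y)},y)$, so $\sigma(h(y))\le\sigma(h(x))$.

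Next, suppose $x\leadsto u\leadsto y$ with $x,y\in W_w$. Then $u\in W$. If $u=v_j$, then $j\le i(y)=i(x)$, and so $v_j\leadsto x\leadsto v_j$ would close a cycle. Hence $u$ is off the path, and \eqref{eq:mono} places it in $W_w$. So $W_w$ is convex, and the recursive call is valid.

The preorder of the returned tree lists $v_0,\dots,v_\ell$ first, and then the classes by increasing label. Consider an edge $(x,y)$ of $G[W]$. If $x=v_j$, then $y$ is a later path vertex or satisfies $i(y)\ge j$; either way it is a descendant of $x$. If $x$ is off the path and $y$ is on it, then $y$ precedes $x$. If both are off the path, then by \eqref{eq:mono} either $y$ precedes $x$, or they are in the same class and induction applies. So there is no anti-cross edge.
\end{proof}

\subsection{Time complexity analysis}

The final $z$ of step 1 is big, and it reaches no other big vertex. To see this, suppose it reaches a big vertex $x$. When $x$ was examined, the current value of $z$ reached the final one, and hence reached $x$. So $z$ was set to $x$ at that time, and $x$ reaches the final $z$. By acyclicity they are equal.

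By Hoeffding's inequality, w.h.p.\ every big vertex reaches at least $|W|/3$ vertices of $W$, and every other vertex reaches at most $2|W|/3$. If $i(w)<\ell$, the class $W_w$ avoids all vertices reachable from $z$. If $i(w)=\ell$, then $w$ is not big and reaches all of $W_w$. In both cases $|W_w|\le2|W|/3$, so the recursion has depth $O(\log n)$.

One call makes $O(|W|\log n)$ reachability queries and $O(|W|)$ evaluations of $\mathit{next}$. The sets at one depth are disjoint. With Lemma~\ref{lem:next}, the whole tree costs $\Ot(n)$ reachability queries. We maintain one reachability structure for $G$ and one for each of the $\Ot(1)$ graphs $G_S$. This yields the following theorem.

\begin{theorem}\label{thm:dag}
Suppose reachability in a fully dynamic DAG on $2n$ vertices can be maintained w.h.p.\ with worst case edge update time $u$ and query time $q\ge1$. Then, against an oblivious adversary, a DFS tree of an $n$-vertex DAG can be maintained w.h.p.\ in $\Ot(u+nq)$ worst case time per edge update. In particular, $O(n^{1.529})$ time suffices, after polynomial preprocessing.
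\end{theorem}

\section{Applications}\label{sec:app}

Sections~\ref{sec:look} and \ref{sec:full} use nothing about DFS except that it is a run. Each of the following computations consists of at most two runs.

\begin{enumerate}
\item {\em Strongly connected components.} The algorithm of Kosaraju and Sharir \cite{Sharir} performs one DFS of $G$ and one of its reverse. The second takes its roots in the reverse finishing order of the first. It yields the components in topological order. We keep one structure for each direction.
\item {\em BFS tree and distances from a source.} Let $U$ be the set of undiscovered vertices. For each vertex $v$ taken from the queue, call $\mathit{First}(v)$ until it fails, and remove and enqueue each vertex returned.
\item {\em Circuit evaluation.} Take a circuit of NOR gates numbered in topological order, and let $N(v)$ be the inputs of gate $v$. Start with $U=V$ and process the gates in order. Gate $v$ has value $0$ exactly when $\mathit{First}(v)$ succeeds, and in that case we remove it.
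\item {\em Lexicographically first maximal independent set.} Direct each edge towards its smaller endpoint. The set consists of the gates of value $1$ in the resulting NOR circuit.
\end{enumerate}

\begin{theorem}\label{thm:app}
The bounds of Theorems~\ref{thm:main}, \ref{thm:look} and \ref{thm:uncond} hold for each of these four problems under vertex updates.
\end{theorem}

\section{Lower Bounds}\label{sec:lower}

The converse of Theorem~\ref{thm:main} follows the standard pattern of \cite{HKNS}. Call a dynamic algorithm \emph{truly subquadratic} if, for some constants $a\ge2$ and $0<\eps\le1$, it processes $t$ updates in $O(n^a+t\,n^{2-\eps})$ time. We require correctness with probability at least $2/3$ on every fixed sequence of polynomial length.

Suppose such an algorithm maintains some DFS tree from a fixed source in a DAG under vertex updates. Given an $N\times N$ matrix, cut it into blocks of side $b=\lceil N^{1/a}\rceil$. For each block $M'$, form a DAG with a source $r$, a vertex for each column, and a vertex for each row. It has an edge from column $j$ to row $i$ when $M'[i,j]=1$.

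For a vector $x$, one update at $r$ makes its out-neighbors the columns selected by $x$. Row $i$ then lies in the DFS tree exactly when its product with this part of $x$ is $1$. We amplify by majority and combine the blocks. The $N$ vectors take total time
\[ \Ot\big((N/b)^2(b^a+Nb^{2-\eps})\big)=\Ot(N^{3-\eps/a}). \]

The same graph serves for BFS. For strongly connected components, add an edge from every row to $r$. For the last two problems of Section~\ref{sec:app}, order the vertices as $r$, then the columns, then the rows, and join $r$ to the columns \emph{not} selected. A row then has value $1$ exactly when its product is $0$. Together with Theorems~\ref{thm:main} and \ref{thm:app}, we obtain the following.

\begin{theorem}\label{thm:lower}
OMv has a truly subcubic algorithm if and only if any one, and hence all, of the following have truly subquadratic algorithms under vertex updates: the ordered DFS forest of a directed graph; an arbitrary DFS tree from a fixed source in a DAG; and each of the four problems of Section~\ref{sec:app}.
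\end{theorem}

\section{Conclusion}

A search asks its questions one at a time, and each answer changes the next question. We have shown that it can nevertheless be driven by online Boolean matrix-vector products, with only a polynomial loss in the saving. Under vertex updates, this places directed DFS, and even ordered DFS, in the same class as OMv. It also gives the first superpolylogarithmic improvement over recomputation for these problems.

The reduction of Section~\ref{sec:lower} does not give a quadratic bound for edge updates, and Theorem~\ref{thm:dag} shows that polynomial savings are available there for DAGs. We leave open whether edge updates to a general directed graph can be handled in the time needed for reachability.

\end{document}
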